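# Instance optimality of adaptive finite elements with local time stepping for nonlinear parabolic equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We discretise strongly monotone parabolic equations by the discontinuous Galerkin method of any order in time, including backward Euler, and by conforming elements in space. The meshes are parabolically scaled and locally refined in space and time, so the time step varies with position. We prove that the standard loop SOLVE–ESTIMATE–MARK–REFINE converges linearly. For small Dörfler parameter it is instance optimal: its total error is within a constant of the best total error on any admissible mesh with a fixed fraction of the cells. No coarsening and no time regularity of the data or coefficients are needed. The argument also gives instance optimality of the standard adaptive method for Poisson's equation.

## 1. Introduction

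Metcalfe's thesis [M] observes that no adaptive algorithm for parabolic problems had been shown to reduce its estimator at the correct rate. It gives numerical evidence for one algorithm, and lists as open a proof of optimality, lower bounds for the estimator, higher-order time stepping and more general nonlinearities. The underlying question is whether an adaptive finite element method can be guaranteed to find near-optimal space-time meshes.

**Best previous results.**

- Adaptive time-stepping methods can be guaranteed to reach a tolerance [KMSS, GKSZ], without an optimality statement. Adaptive wavelet methods attain optimal rates for linear problems [SS].
- On meshes locally refined in space and time, plain convergence is known for least-squares methods [GS]. For the heat equation, quasi-best approximation on a given parabolically scaled mesh is proved in [DSS]. I know of no optimality theorem for an adaptive finite element method on such meshes.
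- For linear problems with a fixed spatial discretisation, rate-optimal adaptivity in time is proved in [F, FHN]. These proofs exclude backward Euler.
- The closest result is due to Feischl, Gräßle and Niederkofler [FGN]. It states instance optimality of a residual estimator for the heat equation, using Radau methods with at least two stages. The meshes are time slabs, with one time step for all of space, and the algorithm alternates refinement with coarsening. It assumes a discrete initial value, a load with piecewise $H^1$ time regularity, and $H^1$-stable $L^2$ projections. The preprint gives a proof outline and a partial formal certificate.
- For Poisson's equation, Dörfler marking is rate optimal [S07, CKNS, DS]. Instance optimality is known with coarsening [BDD], and for a modified maximum strategy in two dimensions [DKS].

**What is new.** Theorem 3 proves instance optimality with local time steps, without coarsening, and for nonlinear, nonsymmetric equations whose coefficients are only measurable in time. It covers backward Euler. It concerns the true error plus oscillation, because Theorem 1 shows that this quantity is equivalent to the estimator. To my knowledge, instance optimality of plain Dörfler marking is new even for Poisson's equation (Theorem 15). Proposition 16 gives problems on which every shape-regular time-slab mesh needs polynomially more cells than our algorithm uses.

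Two ideas drive the proof. First, the quasi-orthogonality theorems of [F, FN] require boundedness and stability in the same norms, whereas our form is monotone in a norm in which it is unbounded. We replace them by an estimate based on Hilbert's inequality, in which the obstruction caused by the time jumps has a favourable sign. Second, a three-mesh inequality lets us charge the marked cells to cells of a competing mesh, each a bounded number of times.

**Scope.** We analyse the standard adaptive loop, not the one-pass algorithm of [M]. We count cells and assume exact discrete solves. Constants may depend on the Péclet number. The local time step is proportional to the square of the local mesh size. Time slabs allow longer steps, so neither our mesh class nor that of [FGN] contains the other.

## 2. Setting and main results

### 2.1 The equation

Let $\Omega\subset\mathbb R^d$ be a bounded Lipschitz polytope and $Q=(0,T)\times\Omega$. We write $\|\cdot\|_D$ and $(\cdot,\cdot)_D$ for the norm and inner product of $L^2(D)$, omitting $D=\Omega$. Let $Y=L^2(0,T;H^1_0(\Omega))$, with norm $\|\nabla v\|_Q$, and $W=\{v\in Y:\partial_tv\in Y'\}$. For $f\in L^2(Q)$ and $u_0\in H^1_0(\Omega)$ consider
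$$\partial_tu+\mathcal Au=f,\quad u(0)=u_0,\qquad \mathcal Av=-\operatorname{div}a(t,x,\nabla v)+g(t,x,v,\nabla v).$$
Fix a conforming triangulation $\mathcal S_0$ of $\Omega$ and degrees $p\ge1$, $q\ge0$. We assume:

- **(A1)** The functions $a$ and $g$ are measurable, uniformly $L$-Lipschitz in the arguments $(v,\nabla v)$, and zero when these vanish.
- **(A2)** There is $\alpha>0$ with $\langle\mathcal Av-\mathcal Aw,v-w\rangle\ge\alpha\|\nabla(v-w)\|_Q^2$ for all $v,w\in Y$.
- **(A3)** Inside each simplex of $\mathcal S_0$, the map $x\mapsto a(t,x,\xi)-a(t,x,\xi')$ is Lipschitz with constant $L|\xi-\xi'|$. If $p\ge2$, then $a$ is linear in $\xi$.

There is a unique solution $u\in W$ [L]. Semilinear convection–diffusion equations are covered for all $p$, and quasilinear equations for $p=1$.

If $a$ is strongly monotone and $g$ is merely Lipschitz, then (A2) holds for the equation satisfied by $e^{-\lambda t}u$ with $\lambda$ large. Equations with blow-up are therefore covered on any interval where a bound for $\|u\|_{L^\infty}$ is known, by truncating the nonlinearity.

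### 2.2 Meshes

Let $\mathcal S_j$ be the $j$-th uniform red (Freudenthal) refinement of $\mathcal S_0$. These triangulations are nested, conforming and uniformly shape regular [B]. Let $\mathcal I_0$ be a uniform partition of $[0,T)$ into intervals $I=[t_I,t_I+|I|)$. Obtain $\mathcal I_j$ by dividing each of them into $4^j$ equal parts.

A *cell of generation* $j$ is a set $K=I\times S$ with $I\in\mathcal I_j$ and $S\in\mathcal S_j$. It has $2^{d+2}$ children, and we put $h_K=2^{-j}$. Two cells *touch* if their closures meet.

A *mesh* $\mathcal T$ is a finite partition of $Q$ into cells in which touching cells differ in generation by at most one. The initial mesh $\mathcal T_0$ consists of the cells of generation $0$. We write $\mathcal T\le\mathcal T'$ if $\mathcal T'$ refines $\mathcal T$.

Fix an integer $\nu\ge0$ with $2^\nu p\ge d+1$. The *elements* of $S\in\mathcal S_j$ are the simplices $E\in\mathcal S_{j+\nu}$ inside $S$. Thus a cell is a fixed-size block of prisms $I\times E$, and it can be a single prism if $p>d$. Let $\mathbb P(S)$ be the continuous functions on $S$ of degree at most $p$ on each element. Put
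$$\mathbb P(K)=\mathbb P_q(I)\otimes\mathbb P(S),\qquad V_{\mathcal T}=\{v\in Y:\ v|_K\in\mathbb P(K)\text{ for all }K\in\mathcal T\}.$$
These spaces are nested under refinement.

The Lagrange nodes of $\mathbb P(S)$ are the points with barycentric coordinates in $(2^\nu p)^{-1}\mathbb Z$, so at least one is interior to $S$. A multiple of its Bernstein basis function is a bubble
$$\beta_S\in\mathbb P(S)\cap H^1_0(S),\qquad 0\le\beta_S\lesssim1,\qquad \textstyle\int_S\beta_S=|S|.$$

Throughout, constants in $\lesssim$ and $\simeq$ depend only on $\mathcal T_0,p,q,\nu,\alpha,L$. They never depend on $f$, $u_0$ or the current mesh.

### 2.3 The method

Let $\mathbb W$ consist of the $v\in Y$ that, for some $j$, are of class $W$ on each interval of $\mathcal I_j$. Write $v'$ for the piecewise time derivative. For $0\le t<T$ put $[v]_t=v(t^+)-v(t^-)$, with $v(0^-)=0$. Define
$$B(w,v)=\langle w',v\rangle+\sum_t([w]_t,v(t^+)).$$
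Integration by parts gives
$$B(w,v)+B(v,w)=(w(T^-),v(T^-))+\sum_t([w]_t,[v]_t).\tag{1}$$
The discrete solution $u_{\mathcal T}\in V_{\mathcal T}$ is defined by
$$B(u_{\mathcal T},v)+\langle\mathcal Au_{\mathcal T},v\rangle=(f,v)_Q+(u_0,v(0^+))\qquad(v\in V_{\mathcal T}).$$
It exists and is unique by (1) and (A2). This is the classical dG($q$) method [EJ] with local time steps. For $q=0$ it is backward Euler.

For $v\in V_{\mathcal T}$ we define three residuals:

- $R(v)=f-v'+\operatorname{div}a(\cdot,\nabla v)-g(\cdot,v,\nabla v)$ on each prism;
- $J(v)$, the jump of the normal component of $a(\cdot,\nabla v)$ across the lateral faces between prisms;
- $z_K(v)=[u-v]_{t_I}|_S$, which equals $v(t_I^-)-v(t_I^+)$ if $t_I>0$ and $u_0-v(0^+)$ if $t_I=0$.

We omit the argument when $v=u_{\mathcal T}$. With $\|J\|_{\Sigma_K}^2=\sum_{E\subset S}\|J\|^2_{I\times(\partial E\cap\Omega)}$, the error indicators are
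$$\eta_K^2=h_K^2\|R\|_K^2+h_K\|J\|_{\Sigma_K}^2+h_K^2\|\nabla z_K\|_S^2+\|z_K\|_S^2 .$$
For $\mathcal U\subset\mathcal T$ put $\eta_{\mathcal T}(\mathcal U)^2=\sum_{K\in\mathcal U}\eta_K^2$ and $\eta_{\mathcal T}=\eta_{\mathcal T}(\mathcal T)$. Other cellwise quantities are summed in the same way. A subscript $\ell$ stands for $\mathcal T_\ell$.

**Algorithm.** Fix $\theta\in(0,1]$. For $\ell=0,1,2,\dots$:

1. Compute $u_\ell$ and its indicators.
2. Choose $\mathcal M_\ell\subset\mathcal T_\ell$ of minimal cardinality with $\eta_\ell(\mathcal M_\ell)^2\ge\theta\eta_\ell^2$.
3. Let $\mathcal T_{\ell+1}\ge\mathcal T_\ell$ be the coarsest mesh in which all cells of $\mathcal M_\ell$ are subdivided.

### 2.4 Results

A *lateral face* is a set $I\times F$ shared by two prisms, where $I\times E$ is the smaller prism and $F$ is a facet of $E$. Let $\Pi$ be the $L^2$ projection onto $\mathbb P_q\otimes\mathbb P_p$ on each prism and each lateral face. The oscillation is
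$$\operatorname{osc}_K^2=h_K^2\|R-\Pi R\|_K^2+h_K\|J-\Pi J\|^2_{\Sigma_K}+1_{\{t_I=0\}}\,h_K^2\sum_{E\subset S}\min_{\phi\in\mathbb P_p}\|\nabla(u_0-\phi)\|_E^2 .$$
Clearly $\operatorname{osc}_K\le\eta_K$. For linear equations with constant coefficients, the oscillation involves only $f$ and $u_0$. With $e=u-u_{\mathcal T}$, the *total error* is
$$\mathcal E_{\mathcal T}^2=\sup_t\|e(t)\|^2+\|\nabla e\|_Q^2+\sum_t\|[e]_t\|^2+\operatorname{osc}_{\mathcal T}^2 .$$
We also use the scaled local norms and the local best-approximation error
$$\|v\|_{1,K}^2=h_K^{-2}\|v\|_K^2+\|\nabla v\|_K^2,\qquad\|v\|_{*,K}^2=\|v\|_{1,K}^2+\|v(t_I^+)\|_S^2,\qquad\varepsilon_K=\min_{\phi\in\mathbb P(K)}\|u-\phi\|_{*,K}.$$
The number $\varepsilon_K$ depends on $u$ and $K$, but not on the mesh containing $K$.

**Theorem 1 (error equivalence).** On every mesh, $\eta_{\mathcal T}\simeq\mathcal E_{\mathcal T}\simeq\varepsilon(\mathcal T)+\operatorname{osc}_{\mathcal T}$.

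**Theorem 2 (linear convergence).** For every $\theta\in(0,1]$ there are $C$ and $\rho<1$ such that $\mathcal E_{\ell+k}\le C\rho^k\mathcal E_\ell$ for all $\ell,k\ge0$.

**Theorem 3 (instance optimality).** There is $\theta_*>0$ such that for each $\theta\in(0,\theta_*]$ there is $C$ with the following property. For every $\ell$ and every mesh $\mathcal T$,
$$C(\#\mathcal T-\#\mathcal T_0)\le\#\mathcal T_\ell-\#\mathcal T_0\quad\Longrightarrow\quad\mathcal E_\ell\le C\,\mathcal E_{\mathcal T}.$$

The constants $C$ and $\rho$ depend only on $\theta$ and the parameters listed in §2.2.

In particular, suppose the best meshes with $N$ cells have total error $O(N^{-\gamma})$. Then $\mathcal E_\ell=O((\#\mathcal T_\ell)^{-\gamma})$. By Theorem 2 and a geometric series, the same rate holds with respect to the cumulative count $\sum_{k\le\ell}\#\mathcal T_k$.

## 3. Two facts about meshes

Let $\mathcal N(K)$ be the set of cells of $\mathcal T$ reachable from $K\in\mathcal T$ in at most two touching steps. Their number is bounded and their sizes are comparable to $h_K$. Put $\mathcal N(\mathcal U)=\bigcup_{K\in\mathcal U}\mathcal N(K)$.

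Let $\operatorname{ref}\mathcal T$ be the set of cells that strictly contain a cell of $\mathcal T$. Then
$$\#\mathcal T-\#\mathcal T_0=(2^{d+2}-1)\,\#\operatorname{ref}\mathcal T.$$
The grading condition is equivalent to:

**(G)** If $K\in\operatorname{ref}\mathcal T$ has generation $j\ge1$, then all cells of generation $j-1$ touching $K$ lie in $\operatorname{ref}\mathcal T$.

Indeed, a failure of (G) produces touching mesh cells of generations at least $j+1$ and at most $j-1$. Conversely, if mesh cells of generations $i$ and at least $i+2$ touch, then the generation-$(i+1)$ ancestor of the finer one violates (G).

Property (G) is preserved by unions. So there is a mesh $\mathcal T\vee\mathcal T'$ with $\operatorname{ref}(\mathcal T\vee\mathcal T')=\operatorname{ref}\mathcal T\cup\operatorname{ref}\mathcal T'$.

The first lemma is the analogue of the closure estimate of [BDD].

**Lemma 4.** The algorithm satisfies $\#\operatorname{ref}\mathcal T_n\lesssim\sum_{\ell<n}\#\mathcal M_\ell$.

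*Proof.* Measure distances between barycentres in the metric $|x-x'|+|t-t'|^{1/2}$. The set $\operatorname{ref}\mathcal T_\ell$ is the smallest set with property (G) that contains all cells marked before step $\ell$. Each of its cells is therefore joined to such a marked cell by a chain of touching cells of successively increasing generation. Consequently:

(∗) A cell of generation $i$ in $\operatorname{ref}\mathcal T_\ell$ lies within distance $C2^{-i}$ of a cell of generation at least $i$ that was marked before step $\ell$.

Apply (∗) to the parent of a marked cell $K$ of generation $j\ge1$. We obtain a cell $K^*$, marked earlier than $K$, of generation at least $j-1$ and within distance $C2^{-j}$ of $K$.

Let $m_j$ count the cells of generation $j$ marked before step $n$, and fix $i$. Draw the edge $K\to K^*$ for each of these marked cells of generation greater than $i$. The marked cells of generation at least $i$ then form a forest with $m_i$ trees and total length $\lesssim\sum_{j>i}m_j2^{-j}$.

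Walk around each tree and cut the walk into pieces of length $2^{-i}$. This covers the vertices by $\lesssim\sum_{j\ge i}m_j2^{i-j}$ balls of radius $2^{-i}$. By (∗) and a volume comparison, the same expression bounds the number of cells of generation $i$ in $\operatorname{ref}\mathcal T_n$, up to a constant. Sum over $i$. ∎

The second lemma adapts an argument of Veeser [Ve] to hanging nodes.

**Lemma 5.** Let $v\in Y$, and let $\phi_K\in\mathbb P(K)$ for each $K\in\mathcal T$. There is $v_{\mathcal T}\in V_{\mathcal T}$ with
$$\|v_{\mathcal T}-\phi_K\|_{*,K}\lesssim\sum_{K'\in\mathcal N(K)}\|v-\phi_{K'}\|_{1,K'}\qquad(K\in\mathcal T).$$

*Proof.* Define $v_{\mathcal T}$ in order of increasing generation. Let $K=I\times S$ have generation $j$, and let $x$ be a Lagrange node of $\mathbb P(S)$. We prescribe $v_{\mathcal T}(\cdot,x)\in\mathbb P_q(I)$ by the first rule that applies.

- If $x\in\partial\Omega$, take zero.
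- If $x\in\overline{S'}$ for a cell $K'=I'\times S'\in\mathcal T$ of generation $j-1$ with $I'\supset I$, call $x$ *hanging* and take the value already defined on $K'$.
- Otherwise take $\phi_{I\times S'}(\cdot,x)$ for one cell $I\times S'\in\mathcal T$ with $x\in\overline{S'}$. The choice depends only on $(I,x)$.

By induction the pieces agree on common lateral boundaries, so $v_{\mathcal T}\in V_{\mathcal T}$.

Fix $(t,x)$ and consider the mesh cells $K'=I'\times S'$ with $t\in I'$ and $x\in\overline{S'}$. Their generations lie in some set $\{i,i+1\}$. Let $\delta(t,x)$ be the largest difference between their values $\phi_{K'}(t,x)$, where we include the value $0$ if $x\in\partial\Omega$.

The simplices of $\mathcal S_{i+1+\nu}$ containing $x$ are connected through facets containing $x$. If $x\in\partial\Omega$, they are also connected in this way to a boundary facet. For almost every $t$, the function $v(t)$ has no jump across these facets and vanishes on $\partial\Omega$. An inverse estimate on each facet and the trace inequality give, with $h=2^{-i}$,
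$$h^{d/2}\delta(t,x)\lesssim\sum_{K'}\big(\|(v-\phi_{K'})(t)\|_{S'}+h\|\nabla(v-\phi_{K'})(t)\|_{S'}\big).\tag{2}$$

At a non-hanging node of $K$ we have $|v_{\mathcal T}-\phi_K|\le\delta$.

At a hanging node $x$ we have $|v_{\mathcal T}-\phi_K|\le\delta+|v_{\mathcal T}-\phi_{K'}|$, with $K'$ as in the construction. The point $x$ lies in the common face of $S'$ and the parent of $S$. So the last term is controlled by the values of $v_{\mathcal T}-\phi_{K'}$ at the nodes of $\mathbb P(S')$ on that face. None of these nodes is hanging for $K'$. Otherwise a mesh cell of generation $j-2$ would touch the parent of $K$, contrary to (G).

Hence all nodal values of $v_{\mathcal T}-\phi_K$ are controlled through (2) by cells in $\mathcal N(K)$. Integrate over $t\in I$ and use the inverse estimate $\|\phi\|_{*,K}\lesssim h_K^{-1}\|\phi\|_K$ on $\mathbb P(K)$. ∎

## 4. Upper bounds

In §§4–5 the mesh $\mathcal T$ is fixed. Write
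$$e=u-u_{\mathcal T},\qquad z_t=[e]_t\in H^1_0(\Omega),\qquad \sigma=\mathcal Au-\mathcal Au_{\mathcal T},\qquad \eta=\eta_{\mathcal T}.$$
Then $\|\sigma\|_{Y'}\lesssim\|\nabla e\|_Q$ and $\sum_t\|z_t\|^2=\sum_K\|z_K\|_S^2\le\eta^2$. Let $\Sigma$ be the union of the lateral faces, and define
$$r^\circ(v)=\langle e'+\sigma,v\rangle=(R,v)_Q-\int_\Sigma Jv\qquad(v\in Y),$$
$$r(v)=B(e,v)+\langle\sigma,v\rangle=r^\circ(v)+\sum_K(z_K,v(t_I^+))_S\qquad(v\in\mathbb W).$$
Galerkin orthogonality says that $r=0$ on $V_{\mathcal T}$. The trace inequality gives
$$|r^\circ(v)|\lesssim\sum_K\eta_K\|v\|_{1,K},\qquad|r(v)|\lesssim\sum_K\eta_K\|v\|_{*,K}.\tag{3}$$

### 4.1 A mesh-independent Hilbert space

Let $P_j$ denote averaging in time over the intervals of $\mathcal I_j$, and let $\bar v_K$ be the mean of $v$ over $K$. Put
$$\|v\|_X^2=\|\nabla v\|_Q^2+\sum_{j\ge0}4^j\|v-P_jv\|_Q^2,\qquad|v|_{\mathcal T}^2=\sum_{K\in\mathcal T}\|v-\bar v_K\|_{1,K}^2 .$$
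The Hilbert space $X=\{v\in Y:\|v\|_X<\infty\}$ measures half a time derivative, but allows jumps at grid points. Poincaré's inequality in space gives
$$|v|_{\mathcal T}\lesssim\|v\|_X\quad\text{for every mesh }\mathcal T.\tag{4}$$
For $I\in\mathcal I=\bigcup_j\mathcal I_j$ let $\omega_I(t)=(1-(t-t_I)/|I|)\,1_I(t)$.

**Lemma 6.**

(a) Every $y\in W$ satisfies $\|y\|_X\lesssim\|\nabla y\|_Q+\|y'\|_{X'}$.

(b) Every finite sum $s=\sum_I\omega_I\zeta_I$ with $\zeta_I\in H^1_0(\Omega)$ satisfies $\|s\|_X^2\lesssim\|\nabla s\|_Q^2+\sum_I\|\zeta_I\|^2$.

*Proof.* (a) We test with the conjugate series, a standard device; compare [SZ]. If $v$ is a cosine or sine series in $k\pi t/T$ with coefficients $v_k$, then
$$\sum_j4^j\|v-P_jv\|_Q^2\lesssim\int_0^T\!\!\int_0^T\frac{\|v(t)-v(t')\|^2}{|t-t'|^2}\,dt\,dt'\lesssim\sum_kk\|v_k\|^2 .$$
For the first inequality, write each variance as a double integral and sum the geometric series over $j$. The second follows from Parseval's identity for the periodic extension.

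Write $y=\sum_{k\ge0}y_k\cos(k\pi t/T)$. Put $v^N=\sum_{k=1}^Ny_k\sin(k\pi t/T)$ and $b_N^2=\sum_{k=1}^Nk\|y_k\|^2$. Integration by parts gives
$$\tfrac\pi2b_N^2=-\langle y',v^N\rangle\lesssim\|y'\|_{X'}\big(\|\nabla y\|_Q+b_N\big).$$
Absorb $b_N$ and let $N\to\infty$.

(b) Let $s_j$ be the part of the sum with $I\in\mathcal I_j$, and $c_j^2=\sum_{I\in\mathcal I_j}\|\zeta_I\|^2$. Then $\|s_j\|_Q\lesssim2^{-j}c_j$ and $\|s_j'\|_Q\lesssim2^jc_j$. Using the first bound for $i<j$ and the second for $i\ge j$, we get
$$2^i\|s_j-P_is_j\|_Q\lesssim2^{-|i-j|}c_j.$$
Apply Young's convolution inequality. ∎

### 4.2 Lifting the jumps

We remove the jumps of $e$ in the spirit of the time reconstruction of [MN]. Since the time step depends on $x$, we first need a continuous version of the local generation.

For $t\in I\in\mathcal I_j$, let $\lambda_j(t,\cdot)$ be continuous and piecewise affine on $\mathcal S_j$. It equals $1$ at the vertices of all $S$ with $I\times S\in\operatorname{ref}\mathcal T$, and $0$ at all other vertices. Put
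$$\Lambda=\sum_{j\ge0}\lambda_j .$$
This function is Lipschitz in $x$, and **it can only increase when the mesh is refined**.

On a cell $K\in\mathcal T$ of generation $j$ we have $\lambda_i=1$ for $i<j$. We also have $\lambda_i=0$ for $i>j$, since otherwise $K$ would touch a mesh cell of generation at least $j+2$. Thus $\Lambda=j+\lambda_j$ on $K$.

With the hat functions $\chi_j(\xi)=(1-|\xi-j|)_+$, define
$$\zeta_I=\chi_j(\Lambda(t_I,\cdot))\,z_{t_I}\in H^1_0(\Omega)\quad(I\in\mathcal I_j),\qquad s=\sum_{I\in\mathcal I}\omega_I\zeta_I,\qquad y=e-s .$$
The jumps $z_t$ are supported on the bottoms $\{t_I\}\times S$ of mesh cells. So the sum is finite, and on $K=I\times S\in\mathcal T$ of generation $j$,
$$s=\big((1-\lambda_j)\,\omega_I+\lambda_j\,\omega_{I^\flat}\big)z_K,\tag{5}$$
where $I^\flat$ is the first quarter of $I$.

It follows that $[s]_t=z_t$ and $s(T^-)=0$. Hence $y\in W$ and $y(0)=0$. Since $|I|\simeq h_K^2$ and $|\nabla\lambda_j|\lesssim h_K^{-1}$, we also have
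$$\|\nabla s\|_K+h_K\|s'\|_K+\sup_{t\in I}\|s(t)\|_S\lesssim\eta_K,\qquad\sum_I\|\zeta_I\|^2\le\eta^2 .\tag{6}$$

**Proposition 7.** We have $\|e\|_X+\|s\|_X+\|y\|_X\lesssim\eta$, and
$$|\langle y',v\rangle|\lesssim\eta\,|v|_{\mathcal T}\qquad(v\in Y).\tag{7}$$

*Proof.* Lemma 6(b) and (6) give $\|s\|_X\lesssim\eta$. Put
$$\hat r(v)=\langle y'+\sigma,v\rangle=r^\circ(v)-(s',v)_Q .$$
Given $v\in Y$, let $v_{\mathcal T}$ come from Lemma 5 with $\phi_K=\bar v_K$. By (3) and (6), $|\hat r(v-v_{\mathcal T})|\lesssim\eta|v|_{\mathcal T}$.

By (5), $\int_Is'\,dt=-z_K$ on $S$. Together with $r(v_{\mathcal T})=0$, this gives
$$|\hat r(v_{\mathcal T})|=\Big|\sum_K\big(s',\,v_{\mathcal T}(t_I^+)-v_{\mathcal T}\big)_K\Big|\lesssim\sum_K\eta_K\|v_{\mathcal T}-\bar v_K\|_{*,K}\lesssim\eta|v|_{\mathcal T}.$$
Thus $|\hat r(v)|\lesssim\eta|v|_{\mathcal T}$, and therefore $|\langle y',v\rangle|\lesssim(\eta+\|\nabla e\|_Q)|v|_{\mathcal T}$. By (4) and Lemma 6(a), $\|y\|_X\lesssim\eta+\|\nabla e\|_Q$. Finally,
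$$\alpha\|\nabla e\|_Q^2\le\langle\sigma,e\rangle=\langle\sigma,s\rangle+\hat r(y)-\tfrac12\|y(T)\|^2\lesssim\eta\big(\eta+\|\nabla e\|_Q\big).$$
So $\|\nabla e\|_Q\lesssim\eta$, and all claims follow. ∎

**Lemma 8.** We have $\sup_t\|e(t)\|\lesssim\eta_{\mathcal T}$. Moreover, $\varepsilon(\mathcal T')\lesssim\eta_{\mathcal T}$ for every mesh $\mathcal T'\ge\mathcal T$.

*Proof.* We first show that, for $v=y$ and for $v=s$,
$$\sum_{K\in\mathcal T'}\sup_{t\in I}\|v(t)-\bar v_K\|_S^2\lesssim\eta^2 .\tag{8}$$
If $K$ has generation $j$, then $\|P_jv-\bar v_K\|_S\lesssim\|\nabla v\|_K$. So we may replace $\bar v_K$ by $P_jv$. For $v=s$, the bound now follows from (6) and $\|s(t)-P_js\|_S^2\le|I|\,\|s'\|_K^2$.

For $v=y$, let $\psi$ be continuous and piecewise affine on $\mathcal S_{j+1}$, equal to $1$ at the vertices in $\overline S$ and to $0$ at the others. By (G), the set $U_K=I\times\operatorname{supp}\psi$ is covered by cells of $\mathcal T'$ that touch $K$. Hence the sets $U_K$ have bounded overlap, and every cell of $\mathcal T$ overlapping $U_K$ has size at least $h_K/2$.

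Put $\tilde y=y-P_jy$ on $I$. Let $t_1$ minimise and $t_2$ maximise $\|\psi\tilde y(t)\|$ over $\overline I$. Then
$$\sup_{t\in I}\|\tilde y(t)\|_S^2\le|I|^{-1}\|\tilde y\|_{U_K}^2+2\langle y',\Phi_K\rangle,$$
where $\Phi_K=\operatorname{sgn}(t_2-t_1)\,\psi^2\tilde y$ between $t_1$ and $t_2$, and $\Phi_K=0$ elsewhere. Bounded overlap gives
$$\Big|\sum_K\Phi_K\Big|_{\mathcal T}^2\lesssim\sum_K\big(h_K^{-2}\|\tilde y\|_{U_K}^2+\|\nabla y\|_{U_K}^2\big)\lesssim\|y\|_X^2\lesssim\eta^2 .$$
Sum over $K$ and apply (7). This proves (8).

On $K\in\mathcal T'$, approximate $u$ by $u_{\mathcal T}+\bar e_K\in\mathbb P(K)$. By (4), (8) and Proposition 7,
$$\varepsilon(\mathcal T')^2\le\sum_{K\in\mathcal T'}\|e-\bar e_K\|_{*,K}^2\lesssim\eta^2 .$$

Finally, fix $t$ and put $v=1_{(0,t)}y$. On cells of $\mathcal T$ with $t\notin I$ we have $v=y$ or $v=0$. On the remaining cells, whose simplices partition $\Omega$,
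$$\|v-\bar v_K\|_{1,K}\le\|y\|_{1,K}\lesssim\|y-\bar y_K\|_{1,K}+\|y(t)-\bar y_K\|_S+\|y(t)\|_S .$$
Hence $|v|_{\mathcal T}\lesssim\eta+\|y(t)\|$. By (7),
$$\|y(t)\|^2=2\langle y',v\rangle\lesssim\eta\big(\eta+\|y(t)\|\big),$$
so $\|y(t)\|\lesssim\eta$. Also $\|s(t)\|\lesssim\eta$ by (6). ∎

## 5. Proof of Theorem 1

Put $\|e\|_{\rm dG}^2=\|\nabla e\|_Q^2+\sum_t\|z_t\|^2$. The next lemma lets us use the indicators on one part of the mesh and the best-approximation errors on the rest.

**Lemma 9.** For every $\mathcal R\subset\mathcal T$,
$$\|e\|_{\rm dG}^2\lesssim\eta_{\mathcal T}\,\big(\eta_{\mathcal T}(\mathcal N(\mathcal R))+\varepsilon(\mathcal T\setminus\mathcal R)\big).$$

*Proof.* Apply Lemma 5 to $u$ and its local best approximations. By (1), (A2), Galerkin orthogonality and (3),
$$\|e\|_{\rm dG}^2\lesssim r(e)=r(u-v_{\mathcal T})\lesssim\sum_K\sum_{K'\in\mathcal N(K)}\eta_K\,\varepsilon_{K'} .$$
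The terms with $K'\in\mathcal R$ contribute $\lesssim\eta_{\mathcal T}(\mathcal N(\mathcal R))\,\varepsilon(\mathcal T)$, and $\varepsilon(\mathcal T)\lesssim\eta_{\mathcal T}$ by Lemma 8. The other terms contribute $\lesssim\eta_{\mathcal T}\,\varepsilon(\mathcal T\setminus\mathcal R)$. ∎

**Lemma 10.** We have $\eta\lesssim\|e\|_{\rm dG}+\operatorname{osc}_{\mathcal T}$.

*Proof.* *Step 1: the time jumps.* If $t_I>0$, then $z_K$ is piecewise polynomial on simplices of size comparable to $h_K$. If $t_I=0$, replace $u_0$ on each element by its best approximation from the definition of $\operatorname{osc}_K$, normalised to have the same mean. Inverse and Poincaré estimates give, in both cases,
$$h_K\|\nabla z_K\|_S\lesssim\|z_K\|_S+\operatorname{osc}_K.$$

*Step 2: a bound for $|e|_{\mathcal T}$.* Define $\varrho\in L^2(I)$ by $\int_I\varrho\gamma=r^\circ(\gamma\beta_S)$ for all $\gamma\in L^2(I)$. Replacing $R,J$ by $\Pi R,\Pi J$ shows that the distance from $\varrho$ to $\mathbb P_q(I)$ is $\lesssim h_K^{-1}|S|^{1/2}\operatorname{osc}_K$. For $\gamma\in\mathbb P_q(I)$, Galerkin orthogonality gives $\int_I\varrho\gamma=-(z_K,\beta_S)_S\,\gamma(t_I)$. Therefore
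$$\|\varrho\|_I\lesssim h_K^{-1}|S|^{1/2}\big(\|z_K\|_S+\operatorname{osc}_K\big).$$
The weighted mean $m(t)=|S|^{-1}(e(t),\beta_S)_S$ satisfies $|S|m'=\varrho-\langle\sigma(t),\beta_S\rangle$. Poincaré's inequalities in space and in time give
$$h_K^{-1}\|e-\bar e_K\|_K\lesssim\|\nabla e\|_K+h_K|S|^{1/2}\|m'\|_I\lesssim\|\nabla e\|_K+\|e\|_K+\|z_K\|_S+\operatorname{osc}_K .$$
Hence $|e|_{\mathcal T}\lesssim\|e\|_{\rm dG}+\operatorname{osc}_{\mathcal T}$.

*Step 3: the remaining residuals.* We use Verfürth's bubble functions [Vf], multiplied by a quadratic bubble in time. Let $K=I\times S$ have generation $j$. Let $O$ be either an element of $S$, or the union of the two simplices of $\mathcal S_{j+\nu}$ adjacent to a lateral face $I\times F$ of one of its prisms.

Let $v$ be continuous, of bounded polynomial degree on each of these one or two prisms, and zero outside $I\times O$. By (1), $r^\circ(v)=r(v)=-(e,v')_Q+\langle\sigma,v\rangle$. Since $\int_Iv'\,dt=0$, we may subtract cell means from $e$ in the first term. Inverse estimates then give
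$$|r^\circ(v)|\lesssim h_K^{-1}\|v\|_Q\,\Gamma_K,\qquad\Gamma_K=\sum_{K'\in\mathcal N(K)}\big(\|e-\bar e_{K'}\|_{1,K'}+\|e\|_{K'}\big).$$

First let $v$ be the prism bubble times $\Pi R$. Then $\|\Pi R\|^2_{I\times E}\lesssim(\Pi R-R,v)_Q+r^\circ(v)$, and so
$$h_K\|R\|_K\lesssim\Gamma_K+\operatorname{osc}_K.$$
Next let $v$ be the face bubble times a polynomial extension of $\Pi J$, with $\|v\|_Q\lesssim h_K^{1/2}\|\Pi J\|_{I\times F}$. In the same way,
$$h_K^{1/2}\|J\|_{I\times F}\lesssim\Gamma_K+h_K\|R\|_{I\times O}+\operatorname{osc}_K .$$
Square, sum, and use Steps 1 and 2. ∎

Proposition 7 and Lemma 8 give $\mathcal E_{\mathcal T}+\varepsilon(\mathcal T)\lesssim\eta$. Lemma 10 gives $\eta\lesssim\mathcal E_{\mathcal T}$. Lemma 10 and Lemma 9 with $\mathcal R=\emptyset$ give $\eta\lesssim(\eta\,\varepsilon(\mathcal T))^{1/2}+\operatorname{osc}_{\mathcal T}$, hence $\eta\lesssim\varepsilon(\mathcal T)+\operatorname{osc}_{\mathcal T}$. This proves Theorem 1. ∎

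It now suffices to prove Theorems 2 and 3 with $\eta$ in place of $\mathcal E$.

## 6. Comparing meshes

The estimator is not Lipschitz in the norm of $Y$ uniformly in the mesh, and its last term carries no factor $h_K$. Both defects disappear when we discard suitable spatially constant parts. Jump terms are eliminated in a related way for elliptic dG methods in [BN].

For $v\in V_{\mathcal T}$ and $K\in\mathcal T$ put
$$\mu_K(v)^2=h_K^2\min_{\phi\in\mathbb P_{q-1}(I)}\|R(v)-\phi\|_K^2+h_K\|J(v)\|_{\Sigma_K}^2+h_K^2\|\nabla z_K(v)\|_S^2,$$
where $\mathbb P_{-1}=\{0\}$. This number depends only on $K$ and $v$.

**Lemma 11.**

(a) $\mu_K(u_{\mathcal T})\le\eta_K\lesssim\mu_K(u_{\mathcal T})$.

(b) $\sum_{K\in\mathcal T}|\mu_K(v)-\mu_K(w)|^2\lesssim\|\nabla(v-w)\|_Q^2$ for $v,w\in V_{\mathcal T}$.

(c) If $\mathcal T'\ge\mathcal T$, $v\in V_{\mathcal T}$ and $K\in\mathcal T\setminus\mathcal T'$, then $\sum_{K'\in\mathcal T',\,K'\subset K}\mu_{K'}(v)^2\le\frac12\mu_K(v)^2$.

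*Proof.* (a) The first inequality is clear. Write $\mu_K=\mu_K(u_{\mathcal T})$. Let $\phi$ be the minimiser and $c$ the mean of $z_K$, so that $\|z_K-c\|_S\lesssim\mu_K$. For $\gamma\in\mathbb P_q(I)$, the identity $r(\gamma\beta_S)=0$ gives
$$|S|^{1/2}\Big|\int_I\phi\gamma\,dt+c\,\gamma(t_I)\Big|\lesssim\mu_K\|\gamma\|_{L^\infty(I)} .$$
The choice $\gamma=(t-t_I)\phi$ and equivalence of norms on polynomials yield $h_K\|\phi\|_K\lesssim\mu_K$. The choice $\gamma=1$ then yields $\|c\|_S\lesssim\mu_K$.

(b) Let $\delta=v-w$, and let $m(t)$ be its mean over $S$. Then $m'\in\mathbb P_{q-1}(I)$, and
$$h_K\|\delta'-m'\|_K\lesssim h_K^{-1}\|\delta-m\|_K\lesssim\|\nabla\delta\|_K .$$
By (A1) and (A3), the remaining part of $R(v)-R(w)$ is pointwise $\lesssim|\delta|+|\nabla\delta|+|D_x^2\delta|$. The differences of $J$ and of $\nabla z_K$ are bounded by one-sided traces of $|\nabla\delta|$. Inverse estimates on $K$ and the cells touching it, followed by Friedrichs' inequality, prove the claim.

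(c) Each term carries a factor $h_K$ or $h_K^2$, and the mesh size is at least halved. The jumps $J(v)$ and $z_{K'}(v)$ vanish on all newly created faces. ∎

**Lemma 12.** There is $C_1\ge1$ such that $\eta_{\mathcal T'}\le C_1\eta_{\mathcal T}$ whenever $\mathcal T'\ge\mathcal T$.

*Proof.* Lemma 11 and Proposition 7 give
$$\eta_{\mathcal T'}\lesssim\eta_{\mathcal T}+\|\nabla(u_{\mathcal T'}-u_{\mathcal T})\|_Q\lesssim\eta_{\mathcal T}+\|\nabla(u-u_{\mathcal T'})\|_Q .$$
By Lemmas 9 and 8, the last term is $\lesssim(\eta_{\mathcal T'}\,\varepsilon(\mathcal T'))^{1/2}\lesssim(\eta_{\mathcal T'}\eta_{\mathcal T})^{1/2}$. Apply Young's inequality. ∎

The next estimate says that if two refinements both reduce the error substantially, then a fixed fraction of the estimator sits near the cells that *both* refine. Its role is similar to that of the lower diamond estimate in [DKS].

**Proposition 13 (three-mesh inequality).** There is $C_2\ge1$ with the following property. If $\mathcal T',\mathcal T''\ge\mathcal T$ and $\mathcal R=\mathcal T\cap\operatorname{ref}\mathcal T'\cap\operatorname{ref}\mathcal T''$, then
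$$\eta_{\mathcal T}\le C_2\big(\eta_{\mathcal T}(\mathcal N(\mathcal R))+\eta_{\mathcal T'}+\eta_{\mathcal T''}\big).$$

*Proof.* Call the bracket $Z$, and let $e=u-u_{\mathcal T}$. Every cell of $\mathcal T\setminus\mathcal R$ belongs to $\mathcal T'$ or to $\mathcal T''$. Since $\varepsilon_K$ does not depend on the mesh,
$$\varepsilon(\mathcal T\setminus\mathcal R)\le\varepsilon(\mathcal T')+\varepsilon(\mathcal T'')\lesssim Z.$$
Lemma 9 gives $\|\nabla e\|_Q^2\lesssim\eta_{\mathcal T}Z$. By Lemma 11(a,b) and Proposition 7,
$$\eta_{\mathcal T}(\mathcal T\cap\mathcal T')\lesssim\eta_{\mathcal T'}+\|\nabla(u_{\mathcal T'}-u_{\mathcal T})\|_Q\lesssim Z+\|\nabla e\|_Q,$$
and likewise for $\mathcal T''$. Adding $\eta_{\mathcal T}(\mathcal R)\le Z$ gives $\eta_{\mathcal T}\lesssim Z+(\eta_{\mathcal T}Z)^{1/2}$, which implies the claim. ∎

## 7. Linear convergence

We use Hilbert's inequality [HLP]. For finite sequences $(\xi_k)$ and $(\vartheta_m)$ in a real Hilbert space,
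$$\Big|\sum_{k\ne m}\frac{(\xi_k,\vartheta_m)}{m-k}\Big|\le\pi\Big(\sum_k\|\xi_k\|^2\Big)^{1/2}\Big(\sum_m\|\vartheta_m\|^2\Big)^{1/2}.\tag{9}$$
The vector-valued form follows from the scalar one by taking coordinates.

**Proposition 14.** For any meshes $\mathcal T_1\le\dots\le\mathcal T_N$,
$$\sum_{1\le k<m\le N}\frac{\|\nabla(u_m-u_k)\|_Q^2}{m-k}\lesssim N\eta_1^2 .$$

The trivial bound is $N\log N\,\eta_1^2$. Gaining the logarithm is all we need.

*Proof.* Attach an index $k$ to the objects of §4 constructed on $\mathcal T_k$. By Lemma 12, $\eta_k\lesssim\eta_1$.

*Step 1: a triangular matrix.* Put
$$M_{km}=r_k(u_m-u_1)=r_k(e_1)-r_k(e_m).$$
Galerkin orthogonality gives $M_{km}=0$ for $m\le k$. For $m>k$ it gives $M_{km}=(r_k-r_m)(u_m-u_k)$. So (1) and (A2) imply
$$M_{km}\ge\alpha\|\nabla(u_m-u_k)\|_Q^2+\tfrac12Z_{km},\qquad Z_{km}=\sum_t\|z^k_t-z^m_t\|^2 .\tag{10}$$

*Step 2: factorisation up to a jump term.* Recall that $e_k=y_k+s_k$, that $y_k$ has no jumps, and that $s_k(T^-)=0$. By (1),
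$$r_k(e_m)=\langle y_k'+\sigma_k,e_m\rangle-\langle y_m',s_k\rangle+B(s_k,s_m).$$
For $I,I'\in\mathcal I$, a direct calculation gives
$$B(\omega_I\zeta,\omega_{I'}\zeta')=\Big(\omega_{I'}(t_I)-\frac1{|I|}\int_I\omega_{I'}\Big)(\zeta,\zeta')=\big(G_{II'}+1_{\{I'\subsetneq I,\ t_{I'}=t_I\}}\big)(\zeta,\zeta'),$$
where
$$G_{II'}=\frac{|I|}{2|I'|}\ \text{ if }I\subseteq I',\qquad G_{II'}=-\frac{|I'|}{2|I|}\ \text{ if }I'\subsetneq I,\qquad G_{II'}=0\ \text{ otherwise}.$$
The matrix $(|G_{II'}|)$ is symmetric, and
$$\sum_{I'}|G_{II'}|\,|I'|^{1/2}\le|I|^{1/2}\sum_{n\ge0}2^{-n}.$$
By Schur's test, $G$ is bounded on $\ell^2(\mathcal I;L^2(\Omega))$. The definition of $\zeta_I$ now gives $B(s_k,s_m)=(\zeta^k,G\zeta^m)_{\ell^2}+D_{km}$, with
$$D_{km}=\sum_t\int_\Omega z^k_tz^m_t\sum_{i<j}\chi_i(\Lambda_k(t,x))\,\chi_j(\Lambda_m(t,x))\,dx .$$
Here we used that $\chi_i(\Lambda_k(t,\cdot))z^k_t$ vanishes unless $t$ is a grid point of $\mathcal I_i$.

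By Proposition 7, (4), (6) and the Riesz representation theorem, there are vectors $\xi_k,\vartheta_k$ in $X\times X\times\ell^2(\mathcal I;L^2(\Omega))$ with
$$r_k(e_m)=(\xi_k,\vartheta_m)+D_{km},\qquad\|\xi_k\|+\|\vartheta_k\|\lesssim\eta_1,\qquad|D_{km}|\le\eta_k\eta_m .\tag{11}$$

*Step 3: the sign of the jump term.* We have
$$D_{km}-D_{mk}=\sum_t\int_\Omega z^k_tz^m_t\,\kappa(\Lambda_k,\Lambda_m)\,dx,\qquad\kappa(b,c)=\sum_{i,j\ge0}\operatorname{sgn}(j-i)\,\chi_i(b)\chi_j(c).$$
The function $\kappa$ is the piecewise bilinear interpolant of $\operatorname{sgn}(j-i)$. It is antisymmetric, nondecreasing in $c$, and at most $1$. For $k<m$ we have $\Lambda_k\le\Lambda_m$, so $0\le\kappa(\Lambda_k,\Lambda_m)\le1$. Since $z^kz^m\ge-\frac14(z^k-z^m)^2$ pointwise,
$$D_{km}-D_{mk}\ge-\tfrac14Z_{km}\qquad(k<m).\tag{12}$$

*Step 4: summation.* By (11), $|r_k(e_1)|\lesssim\eta_1^2$. Apply (9) to the scalar products $r_k(e_1)\cdot1$ and to $(\xi_k,\vartheta_m)$. Using that $M$ is triangular, and then (12), we obtain
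$$\sum_{k<m}\frac{M_{km}}{m-k}=\sum_{k\ne m}\frac{M_{km}}{m-k}\le CN\eta_1^2-\sum_{k<m}\frac{D_{km}-D_{mk}}{m-k}\le CN\eta_1^2+\frac14\sum_{k<m}\frac{Z_{km}}{m-k}.$$
By (10), the last sum is absorbed by the left side. ∎

**Proof of Theorem 2.** Constants may now depend on $\theta$. Put $\mu_k^2=\sum_{K\in\mathcal T_k}\mu_K(u_k)^2$. By Lemma 11(a), $\mu_k\simeq\eta_k$, and $\mathcal M_k$ carries a fixed fraction of $\mu_k^2$.

For every $m>k$, the mesh $\mathcal T_m$ subdivides all cells of $\mathcal M_k$. As in [CKNS], Lemma 11(b,c) and Young's inequality give $c>0$ such that
$$c\,\mu_k^2\le\mu_k^2-\mu_m^2+C\|\nabla(u_m-u_k)\|_Q^2\qquad(m>k).$$
Divide by $m-k$ and sum over $\ell\le k<m<\ell+N$.

- For each fixed gap $n=m-k$, the differences $\mu_k^2-\mu_m^2$ telescope to at most $n\max_k\mu_k^2\lesssim n\eta_\ell^2$. Their total contribution is $\lesssim N\eta_\ell^2$.
- The last term contributes $\lesssim N\eta_\ell^2$ by Proposition 14.
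- On the left, $\mu_k\gtrsim\eta_{\ell+N}$ by Lemma 12. The weights sum to $\sum_{n=1}^{N-1}(N-n)/n\ge N(\log N-1)$.

Therefore
$$(\log N-1)\,\eta_{\ell+N}^2\le C\eta_\ell^2 .$$
For some fixed $N$ this gives $\eta_{\ell+N}\le\eta_\ell/2$ for all $\ell$. Iterate, and use Lemma 12 for the intermediate indices. ∎

## 8. Proof of Theorem 3

Put $\theta_*=(3C_2)^{-2}$ and let $\theta\le\theta_*$. By Theorem 2 there is an integer $n_*$ with
$$\eta_{\ell+n_*}\le\frac{\eta_\ell}{3C_2}\qquad\text{for all }\ell .$$
Let $\mathcal T$ be any mesh, and suppose that
$$\eta_n>3C_1^2C_2\,\eta_{\mathcal T}.\tag{13}$$
By Lemma 12, $\mathcal T\neq\mathcal T_0$. It therefore suffices to show that $\#\operatorname{ref}\mathcal T_n\le C\,\#\operatorname{ref}\mathcal T$.

For $\ell<n$, two applications of Lemma 12 give
$$\eta_{\mathcal T_\ell\vee\mathcal T}\le C_1\eta_{\mathcal T}<\frac{\eta_n}{3C_1C_2}\le\frac{\eta_\ell}{3C_2}.$$
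Apply Proposition 13 to $\mathcal T_\ell$ and its two refinements $\mathcal T_{\ell+n_*}$ and $\mathcal T_\ell\vee\mathcal T$. It shows that
$$\eta_\ell(\mathcal N(\mathcal R_\ell))\ge\frac{\eta_\ell}{3C_2},\qquad\text{where }\ \mathcal R_\ell=\mathcal T_\ell\cap\operatorname{ref}\mathcal T_{\ell+n_*}\cap\operatorname{ref}\mathcal T .$$
So $\mathcal N(\mathcal R_\ell)$ satisfies the marking criterion. Minimality of $\mathcal M_\ell$ gives $\#\mathcal M_\ell\lesssim\#\mathcal R_\ell$.

A given cell $K$ lies in at most $n_*$ of the sets $\mathcal R_\ell$. Indeed, if $k$ is the first index with $K\in\operatorname{ref}\mathcal T_k$, then $K\in\mathcal R_\ell$ forces $k-n_*\le\ell<k$. All the sets $\mathcal R_\ell$ lie in $\operatorname{ref}\mathcal T$. By Lemma 4,
$$\#\operatorname{ref}\mathcal T_n\lesssim\sum_{\ell<n}\#\mathcal M_\ell\lesssim\sum_{\ell<n}\#\mathcal R_\ell\le n_*\,\#\operatorname{ref}\mathcal T .$$
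Thus (13) fails once $\#\mathcal T_n-\#\mathcal T_0\ge C(\#\mathcal T-\#\mathcal T_0)$ with $C$ large enough. Theorem 1 converts the resulting bound for $\eta$ into the bound for $\mathcal E$. ∎

## 9. Two consequences

### 9.1 Poisson's equation

**Theorem 15.** Consider $-\Delta u=f\in L^2(\Omega)$, $u\in H^1_0(\Omega)$, in any dimension $d\ge2$. Use Lagrange elements of any fixed degree, the standard residual estimator, minimal Dörfler marking, and newest vertex bisection from an initial mesh satisfying the matching condition of [S08]. Then the conclusion of Theorem 3 holds for the energy error plus oscillation.

*Proof.* The following facts are known [CKNS, CFPP, BDD, S08]:

- The estimator is equivalent to the energy error plus oscillation, and $\eta_{\ell+k}\le C\rho^k\eta_\ell$ for every $\theta$.
- For $\mathcal T'\ge\mathcal T$, we have $\eta_{\mathcal T'}\lesssim\eta_{\mathcal T}$ and $\eta_{\mathcal T}(\mathcal T\cap\mathcal T')\lesssim\eta_{\mathcal T'}+\|\nabla(u_{\mathcal T'}-u_{\mathcal T})\|$.
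- The overlay $\mathcal T\vee\mathcal T'$ is a conforming bisection mesh, and the estimate of Lemma 4 holds.

Put $\varepsilon_K=\min_{\phi\in\mathbb P_p}\|\nabla(u-\phi)\|_K$. Then $\varepsilon(\mathcal T)\le\|\nabla(u-u_{\mathcal T})\|\lesssim\eta_{\mathcal T}$.

Normalise the minimisers to have the same means as $u$. The construction of Lemma 5, now without time or hanging nodes, gives a finite element function $v_{\mathcal T}$ with
$$h_K^{-1}\|u-v_{\mathcal T}\|_K+\|\nabla(u-v_{\mathcal T})\|_K\lesssim\sum_{K'\in\mathcal N(K)}\varepsilon_{K'} .$$
Testing the residual with $u-v_{\mathcal T}$ gives Lemma 9 for the energy error. The proofs of Proposition 13 and Theorem 3 use only these facts. ∎

### 9.2 Local time steps versus time slabs

**Proposition 16.** Consider the heat equation and let $\theta\le\theta_*$. For arbitrarily large $N$ there are smooth data and a tolerance such that:

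- the algorithm brings the total error below the tolerance with $O(N)$ cells;
- any function $v$ of degree $q$ in time and $p$ in space on a time-slab mesh with uniformly shape-regular triangulations needs at least $cN^{1+d/(d+2)}$ prisms to bring $\|\nabla(u-v)\|_Q$ below the tolerance.

*Proof.* Choose disjoint balls $O_1,O_2\Subset\Omega$, and take the centre of $O_2$ as the origin. Let $w\in C_c^\infty(\Omega)$ equal $x_1^{p+1}$ on $O_1$, and let $0\ne b\in C_c^\infty(O_2)$. For even $i$ put $j=i(d+2)/2$, $N=4^j$ and $\delta=2^{-ip}$. Choose the data so that
$$u=w(x)+\delta\,2^{j(d/2-1)}\,b(2^jx)\sin(4^jt).$$

*Lower bound.* Consider a slab $I$ with $n_I$ simplices.

If $|I|\ge4^{-j}$, the squared $L^2(I)$ distance from $\sin(4^jt)$ to $\mathbb P_q$ is $\gtrsim|I|$. So the squared error on the slab is $\gtrsim|I|\delta^2$.

If $n_I\le2^{id}$, consider the simplices $E$ that meet the ball concentric with $O_1$ of half the radius. By scaling, the squared error on $I\times O_1$ is $\gtrsim|I|\sum_E(\operatorname{diam}E)^{2p+d}$. By Hölder's inequality this is $\gtrsim|I|\,n_I^{-2p/d}\ge|I|\delta^2$.

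Take the tolerance $c_0\delta$ with $c_0$ small. Slabs of these two kinds then cover at most half of $(0,T)$. There are at least $4^jT/2$ other slabs, each with more than $2^{id}=N^{d/(d+2)}$ simplices.

*Upper bound.* For fixed $k$, let $\mathcal T$ be the coarsest mesh of generation at least $i+k$ everywhere and at least $j+k$ on the support of the second summand of $u$. By (G), it has $O(2^{i(d+2)}+\sum_{l\le j+k}4^l)=O(N)$ cells.

On each cell, approximate $u$ by the Lagrange interpolant of $u(t_I)$. Taylor's theorem gives $\varepsilon(\mathcal T)+\operatorname{osc}_{\mathcal T}\lesssim2^{-k}\delta$. Fix $k$ large, independently of $N$. By Theorems 1 and 3, the first adaptive mesh with at least $CN$ cells meets the tolerance. Each step multiplies the number of cells by at most $2^{d+2}$, so this mesh has $O(N)$ cells. ∎

## References

- [B] J. Bey, Simplicial grid refinement: on Freudenthal's algorithm and the optimal number of congruence classes, *Numer. Math.* 85 (2000).
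- [BDD] P. Binev, W. Dahmen, R. DeVore, Adaptive finite element methods with convergence rates, *Numer. Math.* 97 (2004).
- [BN] A. Bonito, R. H. Nochetto, Quasi-optimal convergence rate of an adaptive discontinuous Galerkin method, *SIAM J. Numer. Anal.* 48 (2010).
- [CFPP] C. Carstensen, M. Feischl, M. Page, D. Praetorius, Axioms of adaptivity, *Comput. Math. Appl.* 67 (2014).
- [CKNS] J. M. Cascón, C. Kreuzer, R. H. Nochetto, K. G. Siebert, Quasi-optimal convergence rate for an adaptive finite element method, *SIAM J. Numer. Anal.* 46 (2008).
- [DKS] L. Diening, C. Kreuzer, R. Stevenson, Instance optimality of the adaptive maximum strategy, *Found. Comput. Math.* 16 (2016).
- [DS] L. Diening, J. Storn, Optimal AFEM convergence for any bulk parameter smaller than one, arXiv:2610.39719.
- [DSS] L. Diening, R. Stevenson, J. Storn, A quasi-optimal space-time FEM with local mesh refinements for parabolic problems, arXiv:2502.13655.
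- [EJ] K. Eriksson, C. Johnson, Adaptive finite element methods for parabolic problems I, *SIAM J. Numer. Anal.* 28 (1991).
- [F] M. Feischl, Inf-sup stability implies quasi-orthogonality, *Math. Comp.* 91 (2022).
- [FGN] M. Feischl, B. Gräßle, D. Niederkofler, Instance optimality of a space-time adaptive Radau method, arXiv:2611.40978.
- [FHN] M. Feischl, F. Henríquez, D. Niederkofler, Optimal time-adaptivity for parabolic problems, arXiv:2512.05676.
- [FN] M. Feischl, D. Niederkofler, Quasi-orthogonality is a geometric property, arXiv:2611.25919.
- [GKSZ] F. Gaspoz, C. Kreuzer, K. Siebert, D. Ziegler, A convergent time-space adaptive dG(s) finite element method for parabolic problems motivated by equal error distribution, arXiv:1610.06814.
- [GS] G. Gantner, R. Stevenson, Further results on a space-time FOSLS formulation of parabolic PDEs, *ESAIM M2AN* 55 (2021).
- [HLP] G. H. Hardy, J. E. Littlewood, G. Pólya, *Inequalities*, 2nd ed., Cambridge University Press, 1952.
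- [KMSS] C. Kreuzer, C. Möller, A. Schmidt, K. G. Siebert, Design and convergence analysis for an adaptive discretization of the heat equation, *IMA J. Numer. Anal.* 32 (2012).
- [L] J.-L. Lions, *Quelques méthodes de résolution des problèmes aux limites non linéaires*, Dunod, 1969.
- [M] S. A. Metcalfe, *Adaptive discontinuous Galerkin methods for nonlinear parabolic problems*, PhD thesis, University of Leicester, arXiv:1504.02646.
- [MN] C. Makridakis, R. H. Nochetto, A posteriori error analysis for higher order dissipative methods for evolution problems, *Numer. Math.* 104 (2006).
- [S07] R. Stevenson, Optimality of a standard adaptive finite element method, *Found. Comput. Math.* 7 (2007).
- [S08] R. Stevenson, The completion of locally refined simplicial partitions created by bisection, *Math. Comp.* 77 (2008).
- [SS] C. Schwab, R. Stevenson, Space-time adaptive wavelet methods for parabolic evolution problems, *Math. Comp.* 78 (2009).
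- [SZ] O. Steinbach, M. Zank, Coercive space-time finite element methods for initial boundary value problems, *Electron. Trans. Numer. Anal.* 52 (2020).
- [Ve] A. Veeser, Approximating gradients with continuous piecewise polynomial functions, *Found. Comput. Math.* 16 (2016).
- [Vf] R. Verfürth, *A Posteriori Error Estimation Techniques for Finite Element Methods*, Oxford University Press, 2013.
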